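\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bfg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dist}{\operatorname{dist}}

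\title{Codes on the Gilbert--Varshamov Bound\\ in Subexponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give deterministic subexponential-time constructions of codes that match
random linear codes in distance and in list-decoding radius. They work over
every fixed alphabet, including the binary one. For all $q\ge 2$,
$\rho\in(0,1-1/q)$ and $\eps>0$ we obtain:
\begin{itemize}
\item Codes of rate $1-h_q(\rho)-\eps$ and relative distance $\rho$, that is,
codes approaching the Gilbert--Varshamov bound. They are constructed, encoded
and decoded deterministically in time $2^{O(n^{1-\eps/20})}$.
\item Codes of the same rate that are list-decodable from a $\rho$-fraction of
errors with constant list size. They are constructed and list-decoded within the
same time bound, and are encoded in polynomial time. The analogous statement
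holds for list-recovery.
\end{itemize}
We also construct, in deterministic time $2^{O(n/\log n)}$, lattice sphere
packings in $\mathbb{R}^n$ of density $2^{-n-o(n)}$, which is the
Minkowski--Hlawka exponent. To our knowledge, every earlier unconditional
deterministic construction of such binary codes or lattices takes exponential
time.

The main step shows that a single algebraic differential equation governs the
intersections of a Reed--Solomon code, written in base $q$, with all Hamming
balls at once. This confines all possible large lists to a set of local patterns
that is small enough to be avoided by exhaustive search.
\end{abstract}

\tableofcontents
\newpage

\section{Introduction}

Over small alphabets, the best known codes are obtained by choosing them at
random. Their quality can be measured by how they meet Hamming balls. Write
$B_\rho(z)$ for the ball of radius $\rho n$ around a $q$-ary word $z$ of length
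$n$. Its size is $q^{h_q(\rho)n-o(n)}$, where $h_q$ is the $q$-ary entropy
function. A code $C$ is \emph{$(\rho,L)$-list-decodable} if
$|C\cap B_\rho(z)|\le L$ for all $z$. With high probability, a random linear
code $C$ has the following properties.
\begin{itemize}
\item \textbf{Below capacity.} At rate $1-h_q(\rho)-\eps$, its minimum distance
exceeds $\rho n$. This is the \emph{Gilbert--Varshamov (GV) bound}
\cite{Gil52,Var57}. It is also $(\rho,O(1/\eps))$-list-decodable \cite{GHK11}.
\item \textbf{Above capacity.} At rate $1-h_q(\rho)+\eps$, every ball contains
$(1\pm o(1))|C||B_\rho|/q^n$ codewords. This is a recent theorem of Doron,
Leonov, Mosheiff, Navas, Resch and Ribeiro \cite{DLM26}.
\end{itemize}
These results do not tell us how to find such a code. The difficulty is much the
same on the two sides of capacity. A linear code with the second property has
only about $q^{\eps n}$ words of weight at most $\rho n$, so it is roughly
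$\eps n$ parity checks away from the GV bound. Constructing binary codes on the
GV bound is one of the oldest problems in coding theory, and constructing binary
codes at list-decoding capacity is a major open problem as well
\cite[Section~8]{KR26}. For both, the known deterministic algorithms take time
$2^{\Omega(n)}$, as does the greedy algorithm from the 1950s. So even the
following question has been open.
\begin{quote}\em
Can a code that is as good as a random linear code be found deterministically
in less than exponential time?
\end{quote}

\subsection{Our Contributions}

We answer this question affirmatively for distance, list-decoding and
list-recovery over every fixed alphabet, and for lattice packings. We give
informal statements here and precise ones in Section~\ref{sec:main}.

\paragraph{The Gilbert--Varshamov Bound.}

\begin{theorem}[Informal; see Theorem~\ref{thm:gv}]\label{thm:inf-gv}
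For all $q\ge2$, $\rho\in(0,1-1/q)$ and $\eps>0$ there are $q$-ary codes of rate
$1-h_q(\rho)-\eps$ and minimum distance greater than $\rho n$ that have a
deterministic encoder and decoder running in time $2^{O(n^{1-\eps/20})}$.
\end{theorem}

The algorithms are uniform. They use no advice and rely on no unproved
assumption.

\paragraph{List-Decoding and List-Recovery.}
For list-decoding, encoding is fast once a short description of the code has
been found.

\begin{theorem}[Informal; see Theorem~\ref{thm:lists}]\label{thm:inf-list}
For all $q\ge2$, $\rho\in(0,1-1/q)$ and $\eps>0$ one can construct, in
deterministic time $2^{O(n^{1-\eps/20})}$, a polynomial-time encodable code of
rate $1-h_q(\rho)-\eps$ that is $(\rho,L)$-list-decodable with $L$ depending only
on $q$ and $\eps$. The list can be computed in time $2^{O(n^{1-\eps/20})}$.
\end{theorem}

The full statement covers list-recovery from errors up to its capacity. It also
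applies to unions of many balls with no increase in $L$, and this is what yields
Theorem~\ref{thm:inf-gv}.

\paragraph{Application to Sphere Packing.}
The Euclidean counterpart of the GV bound is the Minkowski--Hlawka theorem, which
says that some lattice packs $\mathbb{R}^n$ with density at least $2^{-n}$. Later
improvements are by polynomial factors \cite{Kla25}.

\begin{theorem}[Informal; see Theorem~\ref{thm:lattice}]
A lattice in $\mathbb{R}^n$ with packing density $2^{-n-o(n)}$ can be constructed
in deterministic time $2^{O(n/\log n)}$.
\end{theorem}

\paragraph{What Remains Open.}
None of our constructions runs in polynomial time. Our codes are not linear. In
Theorem~\ref{thm:inf-gv} the subexponential cost is paid at every encoding, and
in Theorem~\ref{thm:inf-list} the constant $L$ is far larger than $1/\eps$. We
also do not derandomize the two-sided estimate of \cite{DLM26} above capacity.

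\paragraph{A Glimpse at our Techniques.}
There are $q^n$ balls, so we cannot inspect them one at a time. Doron et al.\
face a similar obstacle in their union bound, and overcome it with one event that
controls all translates of a ball. We use a deterministic object in this role.
We write the symbols of a Reed--Solomon code in base $q$ and compute one
differential equation that is satisfied by every $r$-tuple of message polynomials
lying in a common ball, wherever its center is. It follows that each list,
however long, is essentially determined by fewer than $r$ of its members. Since
differential equations are local, this is already visible in short windows of
Taylor coefficients. We can then search for a constraint on a single window that
rules out all long lists.

\subsection{Additional Context and Related Works}

\paragraph{Constructions Approaching the GV Bound.}
Conditional expectations give linear codes on the GV bound in time exponential in
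the dimension \cite{PR11}. Under a hardness assumption, one can efficiently
produce a small family of codes most of which meet the bound \cite{CSW09}.
Algebraic geometry codes beat the bound for a range of distances when $q\ge49$ is
a square prime power \cite{TVZ82}. For binary codes of distance $1/2-\gamma$,
Ta-Shma \cite{TS17} achieves rate $\gamma^{2+o(1)}$ in polynomial time (see also
\cite{HMZ26}), whereas the GV rate is $\Theta(\gamma^2)$. Concatenated codes reach
the bound when the inner codes are random \cite{Tho83}; see \cite{MK26} for recent
randomized constructions with one inner code.

\paragraph{List-Decoding over Small Alphabets.}
Over large alphabets, folded Reed--Solomon codes achieve capacity \cite{GR08} with
constant list size \cite{KRSW23}. Over the binary alphabet, multilevel
concatenation reaches the weaker Blokh--Zyablov bound \cite{GR09}. Shortening lists
by passing to an evasive subcode is an established idea \cite{GW13,DKL14}. In those
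works the subcode must evade a subspace or variety that depends on the received
word. Ours must avoid one fixed set, which is why we can search for it.

\paragraph{Hidden Derivatives.}
Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} recently showed how to
list-decode Reed--Solomon codes over prime fields up to capacity, by interpolating
a differential equation in derivatives that the decoder never sees. Jeronimo
\cite{Jer26} analyzed the method with the order of the equation as a free
parameter, and obtained bounds for all rates and for list-recovery. The backward
Taylor substitution and the monomial space with two degree cutoffs in our
Proposition~\ref{prop:interp} come from these papers. We add several unknowns and
multiplicities that depend on the symbol. The latter idea goes back to Koetter and
Vardy \cite{KV03}. Solving such equations by power series is due to Kopparty
\cite{Kop15}, and Lemmas~\ref{lem:descent} and~\ref{lem:prolong} adapt the
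classical use of separants in differential algebra. We prove what we need from all
of these works.

\paragraph{Local Algorithms.}
Section~\ref{sec:gv} uses the color reduction of Cole and Vishkin \cite{CV86} and
the standard local simulation of a greedy algorithm along a coloring \cite{EMR14}.
Li, Gabrys and Farnoud \cite{LGF25} have used distributed coloring to build codes
that correct few errors.

\paragraph{Dense Lattices.}
Lifting codes to lattices attains the Minkowski--Hlawka exponent after an
exponential search \cite{Rus89,GZ07}. The polynomial-time constructions, starting
with \cite{LT87}, have density $2^{-cn}$ with $c>1$.

\section{Main Results}\label{sec:main}

\subsection{Notation and Conventions}

The alphabet is the group $\Z_q$, and $\dist$ is Hamming distance. A \emph{code} of
rate $\kappa/n$ is the image of an injective encoding map $\Z_q^\kappa\to\Z_q^n$.
For a tuple $S=(S_1,\dots,S_n)$ of $\ell$-element subsets of $\Z_q$, put
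\[
B_\rho(S)=\bigl\{x\in\Z_q^n : |\{i: x_i\notin S_i\}|\le\rho n\bigr\}.
\]
For $\ell=1$ these are the Hamming balls. For $0<\rho<1-\ell/q$, the
\emph{list-recovery capacity} is $1-h_{q,\ell}(\rho)$, where
\[
h_{q,\ell}(\rho)=\rho\log_q\frac{q-\ell}{\rho}+(1-\rho)\log_q\frac{\ell}{1-\rho},
\qquad h_q=h_{q,1}.
\]
We write $B+V=\{x+v:x\in B,\ v\in V\}$. The parameters $q,\ell,\rho,\eps$ are
fixed, $\rho$ and $\eps$ are rational, and $n$ is sufficiently large. Constants in
asymptotic notation may depend on the fixed parameters. All algorithms are
deterministic.

\subsection{Small Intersections with All Translates}

\begin{theorem}[Constant list size at capacity]\label{thm:lists}
Let $1\le\ell<q$, $0<\rho<1-\ell/q$ and $0<\eps<1-h_{q,\ell}(\rho)$. There are an
integer $L\le 2^{\poly(q/\eps)}$ and an algorithm with the following behavior. Its
input is $n$ and a nonempty set $V\subseteq\Z_q^n$ with $|V|\le\log_2 n$. In time
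$2^{O(n^{1-\eps/20})}$ it outputs a $\poly(n)$-bit description of a code
$C\subseteq\Z_q^n$ of rate at least $1-h_{q,\ell}(\rho)-\eps$ such that
\[
|C\cap(B_\rho(S)+V)|\le L\qquad\text{for all }S\in\tbinom{\Z_q}{\ell}^n .
\]
Given the description, one can encode in time $\poly(n)$. Given also $S$, one can
list the messages whose encodings lie in $B_\rho(S)+V$ in time
$2^{O(n^{1-\eps/20})}$.
\end{theorem}

The case $V=\{0\}$ is list-recovery, and taking also $\ell=1$ gives
Theorem~\ref{thm:inf-list}. Note that $L$ does not depend on $|V|$.

\subsection{Applications to Distance and Sphere Packing}

\begin{theorem}[The GV bound in subexponential time]\label{thm:gv}
Let $q\ge2$, $0<\rho<1-1/q$ and $0<\eps<1-h_q(\rho)$. For all sufficiently large $n$
there is a code $C^*\subseteq\Z_q^n$ of rate at least $1-h_q(\rho)-\eps$ and minimum
distance greater than $\rho n$. It is $(\rho,2^{\poly(q/\eps)})$-list-decodable, and
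each of the following tasks can be carried out in time $2^{O(n^{1-\eps/20})}$.
\begin{enumerate}
\item Given $n$ and a message, compute its encoding.
\item Given $z\in\Z_q^n$, list all messages whose encodings lie in $B_\rho(z)$.
\end{enumerate}
\end{theorem}

The second task includes unique decoding from $\rho n/2$ errors.

The \emph{packing density} of a full-rank lattice with minimum norm $\lambda_1$ is
the volume of a Euclidean ball of radius $\lambda_1/2$ divided by the determinant of
the lattice.

\begin{theorem}[The Minkowski--Hlawka exponent in subexponential time]\label{thm:lattice}
There is an algorithm that, given $n$, runs in time $2^{O(n/\log n)}$ and outputs a
basis of a full-rank lattice $\Lambda\subseteq\Z^n$ with packing density at least
$2^{-n-O(n(\log\log n)^2/\log n)}$.
\end{theorem}

\section{Proof Overview}

We describe the binary case. Take a prime $p\approx n$ and a Reed--Solomon code over
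$\F_p$ of length $N\approx n/\log_2p$ and dimension $k$, and write each symbol in
binary. Choose $k$ so that $p^k\approx 2^{(1-h_2(\rho)-\eps)n}$. This binary code has
poor distance, as the constant polynomials $0$ and $1$ show. We look for a good
subcode.

\subsubsection*{One Equation for All Balls}

Let $w$ be a product of nonnegative functions of mean one, with one factor for each
evaluation point. In a random code with $p^k$ words, we do not expect any $r$-tuple
of codewords on which $w$ is much larger than $p^{rk}$. In a Reed--Solomon code such
tuples may exist. We show that they all satisfy one differential equation of order
$d$, provided that $w$ exceeds $p^{rk}$ by a factor of about $(p/d)^{rN}$. With
$d=n^{1-\Theta(\eps)}$ this factor costs $O(\eps)$ in rate, and the equation can be
found in time $p^{O(d)}$.

For $r=1$, take $w$ to be the likelihood ratio of the binary symmetric channel with
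output $z$. It is at least $2^{(1-h_2(\rho))n}$ on $B_\rho(z)$. This bounds each list
by $p^{O(d)}$, but the equation depends on $z$. For larger $r$, multiply $r$ such
likelihood ratios and average over all $z$. The result still factors over the
evaluation points, and the averaging loses at most a factor $2^n$. When
$r\gg1/\eps$ we can afford this loss. We obtain an equation $Q[f_1,\dots,f_r]=0$ that
holds whenever $f_1,\dots,f_r$ lie in a common ball.

\subsubsection*{Localizing the Search}

Suppose that $T\gg r$ polynomials lie in one ball. Any $r$ of them are differentially
dependent, so all $T$ satisfy differential equations over some $r-1$ or fewer of them.
Record the first $m$ derivatives of each polynomial at a point of an extension field,
where $m$ is a large multiple of $d$, and call this record a \emph{jet}. Let $\Sigma$
be the set of possible jets. The $T$ jets then lie in a fixed computable set
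$\cE\subseteq\Sigma^T$ of size at most $|\Sigma|^r$.

Since $r\ll\eps T$, a random subset of $\Sigma$ of density $|\Sigma|^{-\eps}$ contains
no tuple from $\cE$ with distinct entries. Since $|\Sigma|=p^{O(d)}$, we can find such
a subset by exhaustive search. By the Chinese remainder theorem, a message polynomial
is just a sequence of jets at different points. If we restrict each jet to our subset,
then every list takes fewer than $T$ values in each position of the sequence. A
list-recoverable outer code now bounds the list size by a constant $L$.

\subsubsection*{From Lists to Distance}

At this stage each codeword has fewer than $L$ others within distance $\rho n$.
Deleting codewords would give distance $\rho n$, but would leave us without an encoder.
We move the codewords instead. Each one is shifted by one of $s$ fixed, nearly
orthogonal masks. Because $L$ does not depend on $|V|$ in Theorem~\ref{thm:lists}, we
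can take $s\gg L$ and still have each codeword interact with fewer than $L$ others. A
greedy choice of masks then succeeds, and the choice at one codeword can be computed
by exploring polynomially many others.

\section{One Equation for All Lists---Proof of Theorem~\ref{thm:lists}}

In Sections~\ref{sec:interp}--\ref{sec:local}, the positive integers $r,T,a$ are
constants, and $p$ is a prime that is sufficiently large in terms of them. We fix
integers
\[
1\le k\le N\le p,\qquad 2\le d\le p/\ln^2p,
\]
and distinct points $\alpha_1,\dots,\alpha_N\in\F_p$. Let $\cP_k$ be the set of
polynomials in $\F_p[X]$ of degree less than $k$, and put
\begin{equation}\label{eq:sigma}
\sigma=N\bigl(\ln(p/d)+3\ln\ln p\bigr).
\end{equation}

\begin{definition}
A \emph{differential polynomial} in $r$ unknowns is a polynomial $Q$ over $\F_p$ in $X$
and the variables $Y_{i,u}$, where $i\in[r]$ and $u\ge0$. For $\bff=(f_1,\dots,f_r)$ we
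write $Q[\bff]\in\F_p[X]$ for the result of replacing each $Y_{i,u}$ by the $u$-th
derivative $f_i^{(u)}$. The \emph{order} of $Q$ in the $i$-th unknown is the largest $u$
such that $Y_{i,u}$ occurs. The \emph{$Y$-degree} is the total degree in the variables
$Y_{i,u}$. We call $Q$ \emph{admissible} if it is nonzero, has order at most $d$ in each
unknown, has $X$-degree less than $p^2$, and has $Y$-degree less than $p$.
\end{definition}

\begin{definition}
An \emph{$r$-ary test} is a tuple $w$ of functions
$w_1,\dots,w_N:\F_p^r\to\mathbb{Q}_{\ge0}$, each with average value at most $1$ and with
values of bit length $p^{O(1)}$. For $\bff\in\cP_k^r$, put
\[
w(\bff)=\prod_{j=1}^N w_j\bigl(f_1(\alpha_j),\dots,f_r(\alpha_j)\bigr).
\]
\end{definition}

A polynomial of degree $p^{O(1)}$ in $O(d)$ variables has $p^{O(d)}$ coefficients. So
arithmetic and linear algebra with such polynomials take time $p^{O(d)}$, and we use this
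without further comment.

\subsection{Interpolation at the Random-Coding Threshold}\label{sec:interp}

\begin{proposition}\label{prop:interp}
Given an $r$-ary test $w$, one can compute in time $p^{O(d)}$ an admissible $Q$ in $r$
unknowns such that $Q[\bff]=0$ for every $\bff\in\cP_k^r$ with
\begin{equation}\label{eq:threshold}
\ln w(\bff)\ge r(k\ln p+\sigma).
\end{equation}
\end{proposition}

\begin{proof}
\emph{The interpolation space.}
For a vector $c=(c_{i,u})_{i\in[r],u\in[d]}$ of nonnegative integers, write
\[
Y^c=\prod_{i,u}Y_{i,u}^{c_{i,u}},\qquad |c|=\sum_{i,u}c_{i,u},\qquad
\omega(c)=\sum_{i,u}u\,c_{i,u}.
\]
Call $c$ \emph{light} if $|c|\le rd(\ln d+3)$. Let $\cQ$ be the span of the monomials
\[
X^{e_0}\,Y_{1,0}^{e_1}\cdots Y_{r,0}^{e_r}\,Y^c
\qquad\text{with } e_0<Nd,\quad e_1,\dots,e_r<d,\quad c\text{ light}.
\]
Their $Y$-degree is at most $rd(\ln d+4)<p$, so every nonzero $Q\in\cQ$ is admissible.
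Moreover, for $\bff\in\cP_k^r$,
\begin{equation}\label{eq:degree}
\deg Q[\bff]<Nd+k\cdot rd(\ln d+4)\le d\,(rk\ln p+5rN).
\end{equation}

\emph{The constraints.}
Put $\lambda=4(r\ln p)^{r+1}$. For each $j\in[N]$ and $y\in\F_p^r$ with $w_j(y)>0$,
compute an integer $t_{j,y}$ such that
\begin{equation}\label{eq:mult}
0\le \ln\bigl(w_j(y)(d/p)^r/\lambda\bigr)-t_{j,y}\le 2 .
\end{equation}
Call $(j,y)$ \emph{active} if $w_j(y)>0$ and $t_{j,y}\ge1$. Since $w_j(y)\le p^r$, we
have $t_{j,y}\le r\ln p$. For each active pair, introduce variables $U,E_1,\dots,E_r$
and substitute
\begin{equation}\label{eq:subst}
X=\alpha_j+U,\qquad
Y_{i,0}=y_i-\sum_{u=1}^d\frac{(-U)^u}{u!}\,Y_{i,u}+U^{d+1}E_i\quad(i\in[r])
\end{equation}
into $Q$. We require the result to be divisible by $U^{d\,t_{j,y}}$. These are
homogeneous linear constraints on $Q$.

Suppose that $Q\in\cQ$ satisfies them, and that $f_i(\alpha_j)=y_i$ for all $i$. Taylor's
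formula at $\alpha_j+U$, which is valid because $k\le p$, gives
\[
y_i=\sum_{u<k}\frac{(-U)^u}{u!}f_i^{(u)}(\alpha_j+U).
\]
Hence \eqref{eq:subst} holds with $Y_{i,u}=f_i^{(u)}(\alpha_j+U)$ and suitable
$E_i\in\F_p[U]$. If $(j,y)$ is active, it follows that $Q[\bff]$ vanishes to order at
least $d\,t_{j,y}$ at $\alpha_j$. If $t_{j,y}\le0$, this is trivially true. By
\eqref{eq:mult}, for $\bff$ satisfying \eqref{eq:threshold} the sum of these orders is at
least
\[
d\bigl(\ln w(\bff)-rN\ln(p/d)-N\ln\lambda-2N\bigr)
\ge d\bigl(rk\ln p+N(3r\ln\ln p-\ln\lambda-2)\bigr).
\]
As $\ln\lambda\le2r\ln\ln p+O(1)$, this exceeds the bound in \eqref{eq:degree} for large
$p$. Therefore $Q[\bff]=0$.

\emph{A nonzero solution exists.}
For an integer $W\ge0$, let $\Pi(W)$ be the number of vectors $c$ with $\omega(c)\le W$,
and let $\Pi^*(W)$ be the number of light ones. The monomials of $\cQ$ with
$\omega(c)\le W$ span a subspace $\cQ_W$ of dimension $Nd^{r+1}\Pi^*(W)$.

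Consider an active pair with $t_{j,y}=t$. In \eqref{eq:subst}, each factor $Y_{i,u}$ comes
with $U^u$ and each factor $E_i$ comes with $U^{d+1}$. So if $Q\in\cQ_W$, every monomial
$U^{e_0}E_1^{e_1}\cdots E_r^{e_r}Y^c$ with $e_0<dt$ that appears after the substitution has
$e_1,\dots,e_r<t$ and $\omega(c)\le W+dt$. There are at most $dt\cdot t^r\,\Pi(W+dt)$ such
monomials. Thus the rank of all the constraints on $\cQ_W$ is at most
\[
\operatorname{rk}(W):=d\,(r\ln p)^{r+1}\sum_{(j,y)\text{ active}}\Pi(W+d\,t_{j,y}).
\]
We show that $\operatorname{rk}(W)<\dim\cQ_W$ for some $W$, by averaging.

Let $\theta=e^{-1/d}$ and $Z=\sum_c\theta^{\omega(c)}<\infty$. If $c$ is drawn with
probability $\theta^{\omega(c)}/Z$, its coordinates are independent geometric variables,
and
\[
\E c_{i,u}=\frac1{e^{u/d}-1}\le\frac du,\qquad
\operatorname{Var}c_{i,u}=\frac1{4\sinh^2(u/2d)}\le\frac{d^2}{u^2}.
\]
So $|c|$ has mean at most $rd(\ln d+1)$ and variance at most $rd^2\pi^2/6$. By Chebyshev's
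inequality, $c$ is light with probability at least $1-\pi^2/(24r)>1/2$.

Now draw $W$ with probability $(1-\theta)\theta^W$, so that $\Pr[W\ge x]=\theta^x$ for
integers $x\ge0$. Then
\[
\E\,\Pi^*(W)=\sum_{c\text{ light}}\theta^{\omega(c)}\ge \frac Z2,\qquad
\E\,\Pi(W+dt)\le\sum_c\theta^{\omega(c)-dt}=e^tZ .
\]
By \eqref{eq:mult} and the normalization of $w$, the sum of $e^{t_{j,y}}$ over the active
pairs is at most $Nd^r/\lambda$. Consequently
\[
\E\operatorname{rk}(W)\le\tfrac14Nd^{r+1}Z<\tfrac12Nd^{r+1}Z\le\E\dim\cQ_W .
\]
Hence the constraints have a nonzero solution in $\cQ$, and Gaussian elimination finds one.
\end{proof}

\subsection{Solving for the Higher Derivatives}

Fix an admissible $Q$ in $r$ unknowns. Let $\cF$ be the set of nonzero polynomials that can
be obtained from $Q$ by taking partial derivatives in $Y$-variables and setting
$Y$-variables to zero, any number of times. A member of $\cF$ is determined by how often
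each variable was differentiated and whether it was then set to zero. So
$|\cF|\le(2p)^{r(d+1)}$. Every member has total degree at most $\Delta:=2p^2$.

\begin{definition}
A nonempty set $\cL\subseteq\cP_k$ is a \emph{$Q$-clique} if $Q[\bff]=0$ for every
$\bff\in\cL^r$, repetitions allowed.
\end{definition}

The next lemma says that all members of a clique satisfy nonsingular equations over a common
base of fewer than $r$ members.

\begin{lemma}\label{lem:descent}
Let $\cL$ be a $Q$-clique. There are $i\in[r]$ and $\bfg=(g_1,\dots,g_{i-1})\in\cL^{i-1}$
with the following property. For every $f\in\cL$ there are $0\le s\le d$ and $P\in\cF$,
involving only the first $i$ unknowns and of order $s$ in the $i$-th, such that
\[
P[\bfg,f]=0\qquad\text{and}\qquad\frac{\partial P}{\partial Y_{i,s}}[\bfg,f]\ne0 .
\]
\end{lemma}

\begin{proof}
All $Y$-degrees are below $p$. So differentiating with respect to a $Y$-variable that occurs
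gives a nonzero polynomial of smaller $Y$-degree.

Among the members of $\cF$ that vanish on $\cL^r$, choose $P_0$ of least $Y$-degree. It
involves some $Y$-variable. Let $Y_{i,u}$ be one with $i$ as large as possible. By
minimality, $\partial P_0/\partial Y_{i,u}$ is nonzero at some $(g_1,\dots,g_i)\in\cL^i$. Put
$\bfg=(g_1,\dots,g_{i-1})$. For $P$ involving only the first $i$ unknowns, write
$P[\bfg,\cdot]\in\F_p[X,Y_{i,0},\dots,Y_{i,d}]$ for the result of substituting $\bfg$ alone.
By the choice of $g_1,\dots,g_i$, we have $P_0[\bfg,\cdot]\ne0$.

Let $f\in\cL$. Consider those $P\in\cF$ that involve only the first $i$ unknowns and satisfy
$P[\bfg,\cdot]\ne0$ and $P[\bfg,f]=0$. The polynomial $P_0$ is one of them. Choose one for
which $P[\bfg,\cdot]$ has least $Y$-degree. This degree is positive; let $s$ be the order of
$P[\bfg,\cdot]$. Setting $Y_{i,s+1},\dots,Y_{i,d}$ to zero in $P$ does not change
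$P[\bfg,\cdot]$, so we may assume that $P$ has order $s$ in the $i$-th unknown. Finally,
$(\partial P/\partial Y_{i,s})[\bfg,\cdot]$ is nonzero and has smaller $Y$-degree, so it does
not vanish at $f$.
\end{proof}

\begin{lemma}\label{lem:prolong}
Let $P\in\cF$ involve only the first $i$ unknowns and have order $s$ in the $i$-th. Put
$A=\partial P/\partial Y_{i,s}$. For each $e\ge1$ there is a differential polynomial $G_e$ in
$i$ unknowns such that
\[
f_i^{(s+e)}=\frac{G_e[\bff]}{A[\bff]^{2e-1}}
\qquad\text{whenever }P[\bff]=0\text{ and }A[\bff]\ne0 .
\]
It has total degree at most $2e\Delta$, order at most $s$ in the $i$-th unknown, and order at
most $d+e$ in the others.
\end{lemma}

\begin{proof}
Define
\[
\cD_0=\frac{\partial}{\partial X}+\sum_{(i',u)\ne(i,s)}Y_{i',u+1}\frac{\partial}{\partial Y_{i',u}},
\qquad G_1=-\cD_0P,\qquad
\cD_1=A\,\cD_0+G_1\frac{\partial}{\partial Y_{i,s}} .
\]
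Differentiating $P[\bff]=0$ gives $A[\bff]f_i^{(s+1)}=G_1[\bff]$, which is the case $e=1$. By
the chain rule, it also gives $A[\bff]\cdot(F[\bff])'=(\cD_1F)[\bff]$ for every $F$. The
quotient rule now shows that we may take
\[
G_{e+1}=A\,\cD_1G_e-(2e-1)\,G_e\,\cD_1A .
\]
This step raises the total degree by at most $2\Delta$, keeps the order in the $i$-th unknown
at most $s$, and raises the bound on the other orders by one.
\end{proof}

For one unknown, the two lemmas give a decoder.

\begin{corollary}\label{cor:decode}
Given a $1$-ary test $w$, one can list all $f\in\cP_k$ with $\ln w(f)\ge k\ln p+\sigma$ in time
$p^{O(d)}$. In particular, there are at most $p^{O(d)}$ of them.
\end{corollary}

\begin{proof}
Compute $Q$ by Proposition~\ref{prop:interp}. For each such $f$ the set $\{f\}$ is a $Q$-clique,
so Lemma~\ref{lem:descent} gives $P$ and $s$ with $P[f]=0$ and $A[f]\ne0$, where
$A=\partial P/\partial Y_{1,s}$. As $\deg A[f]\le2p^2$, some $\beta\in\F_{p^3}$ is not a root of
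$A[f]$. By Lemma~\ref{lem:prolong}, the values $f(\beta),\dots,f^{(s)}(\beta)$ determine
$f^{(u)}(\beta)$ for all $u<k$. These determine $f$ by Taylor's formula. We try all $p^{O(d)}$
choices of $P$, $\beta$ and the initial values, and check each candidate.
\end{proof}

\subsection{Cliques Have Few Local Patterns}\label{sec:local}

Let $\K=\F_{p^a}$ and $m=ad$; note that $m\le p$. The \emph{jet} of $f\in\F_p[X]$ at $\beta\in\K$ is
\[
J_\beta f=\bigl(f(\beta),f'(\beta),\dots,f^{(m-1)}(\beta)\bigr)\in\K^m .
\]
In the following proposition, the exponent $rm$ should be compared with the trivial exponent $Tm$.

\begin{proposition}\label{prop:local}
Suppose that $a$ is sufficiently large in terms of $r$ and $T$. Given an admissible $Q$ in $r$
unknowns, one can compute in time $p^{O(d)}$ a set $\cE\subseteq(\K^m)^T$ of size at most
$|\K|^{rm}$ such that
\[
(J_\beta f_1,\dots,J_\beta f_T)\in\cE
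\]
for every $Q$-clique $\cL$, all $f_1,\dots,f_T\in\cL$ and every $\beta\in\K$.
\end{proposition}

\begin{proof}
A \emph{type} consists of an index $i\in[r]$ and polynomials $P_1,\dots,P_T\in\cF$, each of which
involves the $i$-th unknown and no later one. There are at most $r|\cF|^T\le p^{3rTd}$ types. Given
a type, let $s_\tau$ be the order of $P_\tau$ in the $i$-th unknown, and let $A_\tau$ and
$G_{\tau,e}$ be the polynomials of Lemma~\ref{lem:prolong}. We say that $(f_1,\dots,f_T)$
\emph{has this type} if there is $\bfg\in\cP_k^{i-1}$ with
\[
P_\tau[\bfg,f_\tau]=0\quad\text{and}\quad A_\tau[\bfg,f_\tau]\ne0\qquad\text{for all }\tau\in[T].
\]
By Lemma~\ref{lem:descent}, every $T$-tuple from a clique has some type. We construct a set $\cE_0$
for each type and let $\cE$ be their union.

Fix a type. Consider the following formal variables:
\begin{itemize}
\item the variable $X$;
\item variables for the derivatives of $g_1,\dots,g_{i-1}$ of order less than $d+m$;
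\item for each $\tau\in[T]$, variables for the derivatives of $f_\tau$ of order at most $s_\tau$.
\end{itemize}
Their number $v$ satisfies
\[
v\le1+(r-1)(m+d)+T(d+1)\le\bigl((r-1)a+r+2T\bigr)d .
\]
We regard $A_\tau$ and $G_{\tau,e}$, for $e<m$, as polynomials in these variables, with $f_\tau$ as
the $i$-th unknown.

Let $\cU$ be the space of polynomials over $\K$ in variables $Z_{\tau,u}$, where $\tau\in[T]$ and
$0\le u<m$, that have degree less than $|\K|$ in each variable. Every function $(\K^m)^T\to\K$ is
given by exactly one member of $\cU$. Define a $\K$-linear map $\Phi$ on $\cU$ as follows. For
$u\le s_\tau$, replace $Z_{\tau,u}$ by the variable for $f_\tau^{(u)}$. For $e\ge1$, replace
$Z_{\tau,s_\tau+e}$ by $G_{\tau,e}/A_\tau^{2e-1}$. Then multiply by $\prod_\tau A_\tau^{m^2|\K|}$.
This clears all denominators, since $\sum_{e\le m}(2e-1)=m^2$. The result is a polynomial in the $v$
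formal variables, of total degree at most
\[
T\bigl(m^2|\K|\Delta+m|\K|\cdot2m\Delta\bigr)\le6Tp^4|\K|<p^{a+5}.
\]
So $\Phi$ has rank at most $p^{(a+5)v}$. Let $\cE_0\subseteq(\K^m)^T$ be the common zero set of
$\ker\Phi$. Restriction from $\cU$ to the space of functions on $\cE_0$ is surjective and vanishes on
$\ker\Phi$. Therefore $|\cE_0|\le p^{(a+5)v}$.

Suppose that $(f_1,\dots,f_T)$ has our type, with witness $\bfg$, and let $F\in\ker\Phi$. Substituting
the actual derivatives for the formal variables and applying Lemma~\ref{lem:prolong}, we get
\[
\prod_\tau A_\tau[\bfg,f_\tau]^{m^2|\K|}\cdot F\bigl((f_\tau^{(u)})_{\tau,u}\bigr)=0
\qquad\text{in }\K[X].
\]
The first factor is a nonzero polynomial, so the second factor is the zero polynomial. In particular
it vanishes at every $\beta\in\K$, including the roots of the first factor. Thus
$(J_\beta f_1,\dots,J_\beta f_T)\in\cE_0$ for every $\beta$.

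Summing over the types gives
\[
\log_p|\cE|\le\Bigl(3rT+(a+5)\bigl((r-1)a+r+2T\bigr)\Bigr)d\le ra^2d
\]
when $a$ is large in terms of $r$ and $T$. This is the claimed bound, because $|\K|^{rm}=p^{ra^2d}$.
Finally, $\dim\cU=|\K|^{mT}=p^{O(d)}$, so each kernel and its zero set can be computed in time
$p^{O(d)}$.
\end{proof}

\subsection{The Construction}

The one coding-theoretic result that we use without proof is the following special case of the
list-recovery theorem for folded Reed--Solomon codes.

\begin{theorem}[Kopparty, Ron-Zewi, Saraf and Wootters \cite{KRSW23}]\label{thm:frs}
Let $T\ge2$ and $0<\eta<1$, and let $m_1$ be sufficiently large in terms of $T$ and $\eta$. Let $\K$ be
a finite field with $|\K|>Mm_1$. The $m_1$-folded Reed--Solomon code in $(\K^{m_1})^M$ of dimension
$\lfloor(1-\eta)Mm_1\rfloor$ over $\K$ has at most $(T/\eta)^{O(T/\eta)}$ codewords in any product of
$M$ subsets of $\K^{m_1}$ of size at most $T$. The implied constant is absolute.
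\end{theorem}

This code is $\K$-linear, and its generator matrix consists of powers of a primitive element of $\K$.

\begin{proof}[Proof of Theorem~\ref{thm:lists}]
\emph{Parameters.}
Write $R^*=1-h_{q,\ell}(\rho)$, and set
\[
\eta=\eps/4,\qquad r=\lceil10q/\eps\rceil,\qquad T=\lfloor r/\eta\rfloor+1 .
\]
Let $a\ge3$ be a constant that is large enough for Proposition~\ref{prop:local}. Let
$b=\lceil\log_q(2n)\rceil$, and let $p$ be a prime with $q^b/2<p\le q^b$, so that $n<p<2qn$. Put
\[
N=\lfloor n/b\rfloor,\quad d=\lceil n^{1-\eps/10}\rceil,\quad m=ad,\quad
M=\Bigl\lfloor\frac{R_0N}{am}\Bigr\rfloor,\quad k=Mam,
\]
where $R_0$ is a fixed rational number in $[R^*-\eps/3,\,R^*-\eps/4]$. The standing assumptions of this
section hold for large $n$. Since $N\log_qp=n-o(n)$, we have
\begin{equation}\label{eq:params}
p^k=q^{R_0n-o(n)},\qquad e^\sigma=q^{\eps n/10+o(n)},\qquad p^{O(d)}\le2^{O(n^{1-\eps/20})}.
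\end{equation}

Let $\phi:\F_p\to\Z_q^b$ send an element of $\{0,\dots,p-1\}$ to its base-$q$ digits. For $f\in\cP_k$,
let $\phi(f)\in\Z_q^n$ be the concatenation of $\phi(f(\alpha_1)),\dots,\phi(f(\alpha_N))$, padded with
zeros. This map is injective because $k\le N$. For a sequence $x$ of length $n$, we write $x^{(j)}$ for
its $j$-th block of length $b$.

\emph{The tests.}
For $x\in\Z_q$ and an $\ell$-element set $I\subseteq\Z_q$, define
\[
\gamma_I(x)=\begin{cases}q(1-\rho)/\ell&\text{if }x\in I,\\ q\rho/(q-\ell)&\text{if }x\notin I.\end{cases}
\]
This function has average $1$. Its first value is greater than $1$, and its second is less than $1$. For
$j\in[N]$ and $\mathbf I\in\binom{\Z_q}{\ell}^b$, define
\[
\nu_{j,\mathbf I}(y)=\frac1{2|V|}\sum_{v\in V}\ \prod_{i=1}^b\gamma_{I_i}\bigl(\phi(y)_i-v^{(j)}_i\bigr)
\qquad(y\in\F_p).
\]
Its average over $\F_p$ is at most $q^b/(2p)\le1$. Suppose that $\phi(f)\in B_\rho(S)+v$ for some $v\in V$.
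Keeping only the term of $v$ in each sum, and using $N\log(2|V|)=o(n)$, we obtain
\begin{equation}\label{eq:score}
\prod_{j=1}^N\nu_{j,S^{(j)}}(f(\alpha_j))
\ge\Bigl(\frac{q(1-\rho)}{\ell}\Bigr)^{(1-\rho)n}\Bigl(\frac{q\rho}{q-\ell}\Bigr)^{\rho n}q^{-o(n)}
=q^{R^*n-o(n)} .
\end{equation}
Next, define an $r$-ary test that does not depend on $S$:
\[
w_j(y_1,\dots,y_r)=\mathop{\E}_{\mathbf I}\ \prod_{i=1}^r\nu_{j,\mathbf I}(y_i),
\]
where $\mathbf I$ is uniform. Each $w_j$ has average at most $1$ and can be tabulated in time $\poly(n)$.
Let $Q$ be the polynomial that Proposition~\ref{prop:interp} gives for $w$.

\emph{Every list is a clique.}
Let $\cL_S=\{f\in\cP_k:\phi(f)\in B_\rho(S)+V\}$, and let $\bff\in\cL_S^r$. In the expectation defining
$w_j$, keep only the term $\mathbf I=S^{(j)}$, which has probability at least $q^{-qb}$. By
\eqref{eq:score} and \eqref{eq:params},
\[
w(\bff)^{1/r}\ge q^{R^*n-qn/r-o(n)}\ge q^{(R^*-\eps/10)n-o(n)}\ge p^ke^\sigma .
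\]
The last step uses $R_0+\eps/10<R^*-\eps/10$. Hence $Q[\bff]=0$, and every nonempty $\cL_S$ is a
$Q$-clique. Let $\cE$ be the set that Proposition~\ref{prop:local} gives for $Q$.

\emph{The search.}
Put $m_2=\lceil\eta m\rceil$ and $m_1=m-m_2$. We look for a function $\chi:\K^{m_1}\to\K^{m_2}$ such that
\begin{equation}\label{eq:avoid}
\bigl((x_1,\chi(x_1)),\dots,(x_T,\chi(x_T))\bigr)\notin\cE
\qquad\text{for all distinct }x_1,\dots,x_T\in\K^{m_1}.
\end{equation}
Identify $\K^m$ with a field. For a univariate polynomial $F$ of degree less than $T$ over this field, let
$\chi_F(x)$ consist of the last $m_2$ coordinates of the value of $F$ at $(x,0)\in\K^m$. When $F$ is
uniformly random, the values of $\chi_F$ are uniform and $T$-wise independent. So the expected number of
members of $\cE$ that violate \eqref{eq:avoid} is at most
\[
|\cE|\cdot|\K|^{-m_2T}\le|\K|^{(r-\eta T)m}<1 .
\]
There are $|\K|^{mT}=p^{O(d)}$ choices of $F$. We try them all and fix $\chi=\chi_F$ satisfying
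\eqref{eq:avoid}.

\emph{The code.}
Choose $\beta_1,\dots,\beta_M\in\K$ whose minimal polynomials over $\F_p$ are distinct and have degree $a$.
This is possible because $M\le p$. The map
\[
\cP_k\to(\K^m)^M,\qquad f\mapsto(J_{\beta_1}f,\dots,J_{\beta_M}f)
\]
is $\F_p$-linear. A polynomial in its kernel has $Ma$ distinct roots of multiplicity at least $m$, so it is
zero. Both spaces have dimension $k$, so the map is a bijection.

Let $C_{\mathrm{out}}\subseteq(\K^{m_1})^M$ be the code of Theorem~\ref{thm:frs}. For
$x\in C_{\mathrm{out}}$, let $f_x\in\cP_k$ be the polynomial with
\[
J_{\beta_j}f_x=(x_j,\chi(x_j))\qquad\text{for all }j\in[M].
\]
The map $x\mapsto\phi(f_x)$ is injective. By \eqref{eq:params},
\[
\log_q|C_{\mathrm{out}}|\ge(1-\eta)^2R_0n-o(n)\ge(R^*-5\eps/6)n-o(n).
\]
So a change of base embeds $\Z_q^\kappa$ in the message space of $C_{\mathrm{out}}$ for some
$\kappa\ge(R^*-\eps)n$. Let $C$ be the image of $\Z_q^\kappa$ under the composition of these maps. Its
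description consists of the fields, a primitive element of $\K$, the points $\alpha_j$ and $\beta_j$, and
$F$. All of these are found in time $p^{O(d)}$. Given them, encoding and inverting the encoding take time
$\poly(n)$ by linear algebra.

\emph{List size.}
Fix $S$, and consider the words $x\in C_{\mathrm{out}}$ with $f_x\in\cL_S$. If their $j$-th symbols took $T$
distinct values for some $j$, then Proposition~\ref{prop:local} with $\beta=\beta_j$ would contradict
\eqref{eq:avoid}. So these words lie in a product of sets of size less than $T$. By Theorem~\ref{thm:frs},
there are at most $L=(T/\eta)^{O(T/\eta)}\le2^{\poly(q/\eps)}$ of them.

\emph{Decoding.}
Given $S$, apply Corollary~\ref{cor:decode} to the $1$-ary test $(\nu_{j,S^{(j)}})_{j\in[N]}$. By
\eqref{eq:score} and \eqref{eq:params}, the output contains $\cL_S$. Keep those $f$ with
$\phi(f)\in C\cap(B_\rho(S)+V)$, and return their messages.
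\end{proof}

\section{From Lists to Distance---Proof of Theorem~\ref{thm:gv}}\label{sec:gv}

We need two standard facts. The first is a Johnson-type bound for the masks.

\begin{lemma}\label{lem:masks}
Let $0<\rho<1-1/q$. Put $\tau=1-1/q-\rho$ and $J=\lceil4/\tau^2\rceil$, and fix an integer $s\ge J$. Let
$v_1,\dots,v_s\in\Z_q^n$ be the rows of a matrix whose columns run cyclically through $\Z_q^s$. For
sufficiently large $n$ and every $z\in\Z_q^n$, fewer than $J$ indices $i$ satisfy $\dist(v_i,z)\le\rho n$.
\end{lemma}

\begin{proof}
Fix $J$ rows. For a uniformly random column in $\Z_q^s$, let $\pi_x$ be the fraction of these rows that
contain the symbol $x$. Then $\E\sum_x(\pi_x-1/q)^2\le1/J$, and hence $\E\max_x\pi_x\le1/q+\tau/2$. So the
average relative agreement of these $J$ rows with $z$ is at most $1/q+\tau/2+q^s/n$. For large $n$ this is
less than $1/q+\tau=1-\rho$.
\end{proof}

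\begin{lemma}[Cole and Vishkin \cite{CV86}]\label{lem:color}
Let $L$ be a constant, and consider a graph of maximum degree at most $L$ whose vertices are distinct
$O(n)$-bit strings of equal length. For large $n$, it has a proper coloring with at most $\log_2n$ colors in
which the color of a given vertex can be computed in time $\poly(n)$, using $O(1)$ queries for the neighbors
of a vertex.
\end{lemma}

\begin{proof}
Suppose that $c$ is a proper coloring by $t$-bit strings. For adjacent vertices $x,x'$, let $j(x,x')$ be the
first position where $c(x)$ and $c(x')$ differ. Give $x$ the new color
\[
\bigl\{\bigl(j(x,x'),\,c(x)_{j(x,x')}\bigr):x'\text{ adjacent to }x\bigr\}.
\]
If $x,x'$ are adjacent and $j=j(x,x')$, then $(j,c(x)_j)$ belongs to the new color of $x$ but not to that of
$x'$. So the new coloring is proper. Its colors can be written with $O(\log t)$ bits. Starting from the names
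of the vertices, three rounds leave $O(\log\log\log n)$ bits. The final color of $x$ depends only on the
vertices within distance three of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gv}]
Let $L$ be the constant of Theorem~\ref{thm:lists} for $\ell=1$. Take $J$ and $v_1,\dots,v_s$ from
Lemma~\ref{lem:masks}, with $s=JL$. Put
\[
V=\{v_i-v_j:i,j\in[s]\}.
\]
Then $|V|\le s^2\le\log_2n$ for large $n$. Let $C$ be the code that Theorem~\ref{thm:lists} constructs for
$V$. These choices are not circular, because $L$ does not depend on $V$.

Join distinct $x,x'\in C$ by an edge if $x'\in B_\rho(x)+V$. This relation is symmetric because $V=-V$. The
graph has maximum degree less than $L$, and the neighbors of a vertex can be listed in time
$2^{O(n^{1-\eps/20})}$. Let $c$ be the coloring of Lemma~\ref{lem:color}, with the colors regarded as integers.

By induction on $c(x)$, define $i(x)$ to be the least $i\in[s]$ such that
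\[
\dist\bigl(x+v_i,\ x'+v_{i(x')}\bigr)>\rho n
\qquad\text{for every neighbor }x'\text{ of }x\text{ with }c(x')<c(x).
\]
By Lemma~\ref{lem:masks} with $z=x'+v_{i(x')}-x$, each neighbor excludes fewer than $J$ indices. There are
fewer than $L$ neighbors, so $i(x)$ exists. Define
\[
C^*=\{x+v_{i(x)}:x\in C\},
\]
where the message that was encoded as $x$ is now encoded as $x+v_{i(x)}$.

\emph{Distance and rate.}
Let $x\ne x'$ be in $C$. If they are adjacent, their colors differ, so the shifted words are more than
$\rho n$ apart by construction. If they are not adjacent, then $x'\notin B_\rho(x)+v_{i(x)}-v_{i(x')}$, which
gives the same conclusion. In particular the new encoding is injective, and $C^*$ has the same rate as $C$.

\emph{Encoding.}
Construct $C$, encode the message as $x\in C$, and compute $i(x)$ recursively from its definition. Colors
strictly decrease along the recursion. So the recursion tree has depth at most $\log_2n$ and branching less
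than $L$, and hence $\poly(n)$ nodes. Each node makes $O(1)$ neighbor queries. The total time is
$2^{O(n^{1-\eps/20})}$.

\emph{Decoding.}
If $x+v_{i(x)}\in B_\rho(z)$, then $x\in B_\rho(z-v_1)+V$. By Theorem~\ref{thm:lists}, at most $L$ messages
have this property, and we can list them. We encode each of them into $C^*$ and keep those that land in
$B_\rho(z)$.
\end{proof}

\section{Dense Lattice Packings---Proof of Theorem~\ref{thm:lattice}}

For lattices, the passage from digits to field elements is a group homomorphism. So it suffices to remove the
short vectors around the origin, and Corollary~\ref{cor:decode} lets us find them.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
\emph{Parameters.}
Let $s=\lceil\log_2 n\rceil$ and $D=2s^2+1$, and let $b$ be the largest integer with $D^b\le n$. Split the $n$
coordinates into $N=\lceil n/b\rceil$ blocks of length at most $b$. Let $p$ be a prime in $(n,2n]$, and let
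$d=\lfloor p/s^2\rfloor$, which is at most $p/\ln^2p$ for large $n$. Then
\[
N\ln p=(2+o(1))\,n\ln s,\qquad \sigma=O\Bigl(\frac{n(\log\log n)^2}{\log n}\Bigr),\qquad
p^{O(d)}=2^{O(n/\log n)},
\]
with $\sigma$ as in \eqref{eq:sigma}. Choose an integer $k$ such that
\begin{equation}\label{eq:latk}
0\le(N-k)\ln p-\bigl(n\ln(s+1)+n/2+1+\sigma\bigr)\le2\ln p .
\end{equation}
For large $n$ we have $1\le k\le N$.

For a block $y=(y_1,y_2,\dots)$ of integers, put $\psi(y)=\sum_iD^{i-1}y_i\bmod p$. Applying this to each block
gives a surjective homomorphism $\psi:\Z^n\to\F_p^N$. It is injective on $\{-s^2,\dots,s^2\}^n$ because $D^b<p$.
Define
\[
\Lambda_0=\bigl\{x\in\Z^n:\psi(x)=(f(\alpha_1),\dots,f(\alpha_N))\text{ for some }f\in\cP_k\bigr\}.
\]
This lattice has determinant $p^{N-k}$. Put $\varrho=s\sqrt{n/(2\pi)}$.

\emph{Listing the short vectors.}
For each integer $z$ with $|z|\le n$, compute a rational number $\mu(z)$ of bit length $\poly(n)$ such that
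\[
e^{-1/n}\le(s+1)\,e^{\pi z^2/s^2}\mu(z)\le1 ,
\]
and put $\mu(z)=0$ for $|z|>n$. Since $\sum_{z\in\Z}e^{-\pi z^2/s^2}\le s+1$, we have $\sum_z\mu(z)\le1$. Define
\[
w_j(\xi)=p\sum_{y:\ \psi(y)=\xi}\ \prod_i\mu(y_i)\qquad(\xi\in\F_p),
\]
where $y$ ranges over the integer vectors indexed by the $j$-th block. This is a $1$-ary test, and it is computed
in polynomial time by convolution. Let $x\in\Lambda_0$ have $\|x\|_2\le\varrho$, and let $f$ be its polynomial. By
\eqref{eq:latk},
\[
\ln w(f)\ge N\ln p-n\ln(s+1)-\pi\varrho^2/s^2-1\ge k\ln p+\sigma .
\]
So $f$ is among the $2^{O(n/\log n)}$ polynomials listed by Corollary~\ref{cor:decode}.

Write $x=x'+Dx''$ with integer vectors $x',x''$ and $\|x'\|_\infty\le s^2$. Then $|x_i''|\le2|x_i|/D$ for every $i$,
and so
\[
\|x''\|_1\le\|x''\|_2^2\le4\varrho^2/D^2\le n/s^2 .
\]
There are $2^{O(n\log s/s^2)}\le2^{O(n/\log n)}$ integer vectors $x''$ with $\|x''\|_1\le n/s^2$. The pair $(f,x'')$
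determines $\psi(x')$, and hence $x'$. Thus, in time $2^{O(n/\log n)}$, we can list a set $\mathcal X$ of nonzero
integer vectors that contains every nonzero $x\in\Lambda_0$ with $\|x\|_2\le\varrho$. All entries of these vectors
have absolute value at most $s^2+Dn/s^2\le3n$.

\emph{Removing them.}
Find a prime $P$ with $3n(|\mathcal X|+1)<P\le6n(|\mathcal X|+1)$. For each $x\in\mathcal X$, the polynomial
$\sum_ix_iZ^{i-1}$ is nonzero modulo $P$, so it has fewer than $n$ roots in $\F_P$. By exhaustive search, find
$\zeta\in\F_P$ that is a root of none of these polynomials. Let
\[
\Lambda=\Bigl\{x\in\Lambda_0:\sum_ix_i\zeta^{i-1}\equiv0\pmod P\Bigr\}.
\]
This lattice is defined by linear congruences, so a basis can be computed in polynomial time. Its minimum norm exceeds
$\varrho$. By \eqref{eq:latk},
\[
\det\Lambda\le P\,p^{N-k}\le(s\sqrt e)^n\cdot2^{O(n(\log\log n)^2/\log n)} .
\]
By Stirling's formula, a ball of radius $\varrho/2$ has volume
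\[
2^{-n}\,(2\pi e\varrho^2/n)^{n/2}\,n^{-O(1)}=2^{-n}(s\sqrt e)^n\,n^{-O(1)} .
\]
Dividing this by $\det\Lambda$ gives the claimed density.
\end{proof}

\end{document}
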